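\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bO}{\mathbb O}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\rel}{\mathrm{rel}}

\begin{document}
\title{Multiple $\zeta$-values of depth at most seven\\ and modular complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

{\bf 1. Multiple $\zeta$-values}. The number
$$
\zeta(n_1,\dots,n_m)=\sum_{0<k_1<\dots<k_m}k_1^{-n_1}\cdots k_m^{-n_m},\qquad n_m>1,
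$$
has weight $w=n_1+\dots+n_m$ and depth $m$. As in [G1], let $\overline Z_{w,m}$ be the
$\Q$-span of these numbers modulo lower depth, products and multiples of $\pi^2$.
Let $\cC_{w,m}$ be its motivic version. Let $\cD_{w,m}$ be the component of Goncharov's
dihedral Lie coalgebra of level one, which is defined by the double shuffle relations.
There are surjections
$$
\cD_{w,m}\longrightarrow \cC_{w,m}\longrightarrow \overline Z_{w,m}.
$$
We factor out the line $\cD_{1,1}$, which corresponds to $\zeta(1)$, so only $w>m$ occurs.

\medskip
{\bf 2. The Broadhurst--Kreimer conjecture}. The series
$$
\bO=\frac{x^3}{1-x^2},\qquad \bS=\frac{x^{12}}{(1-x^4)(1-x^6)}
$$
count odd $\zeta$-values and cusp forms for $SL_2(\Z)$. Define integers $d_{w,m}$ by
\begin{equation}\label{BK}
\prod_{w,m}(1-x^wt^m)^{d_{w,m}}=1-\bO t+\bS t^2-\bS t^4 .
\end{equation}

\begin{conjecture}\label{conj} {\rm ([BK], [IKZ], [B2])}
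The spaces $\cD_{w,m}$, $\cC_{w,m}$, $\overline Z_{w,m}$ all have dimension $d_{w,m}$.
\end{conjecture}

Theorems 1.4 and 1.5 of [G1] give $\dim\overline Z_{w,m}\le\dim\cD_{w,m}=d_{w,m}$ for
$m\le3$; the case $m=2$ is Zagier's. Depth four is treated in [G3], by comparing the
rank four modular and Voronoi complexes and using Horozov's calculation [H].
In greater depth I know only of computer verifications in bounded weight, such as [NW].

\medskip
{\bf 3. The results}.

\begin{theorem}\label{main}
a) For $m\le7$ and all $w$ one has
$\dim\overline Z_{w,m}\le\dim\cC_{w,m}\le d_{w,m}$.

b) For $m\le5$ and all $w$ one has $\dim\cD_{w,m}=d_{w,m}$.

c) In depth $\le6$, all relations between the depth one elements of the Lie algebra
$\cC^\vee$ follow from the quadratic ones.

d) If $\dim\cC_{w',4}=d_{w',4}$ for all $w'<w$, then $\dim\cC_{w,m}=d_{w,m}$ for $m=5,6$.
\end{theorem}

For example,
\begin{align*}
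\sum_w\dim\cD_{w,5}\,x^w&=\tfrac15\bigl(\bO(x)^5-\bO(x^5)\bigr)-\bO^3\bS+\bO\bS^2+\bO\bS\\
&=x^{15}+2x^{17}+5x^{19}+9x^{21}+15x^{23}+\cdots .
\end{align*}
As in [G1], the dimensions come from a cohomology calculation.

\begin{theorem}\label{coh}
There is a bigraded Lie coalgebra $\cE$, defined in depth $\le7$, such that
$$
\sum\dim H^q_{(w,m)}(\cE)\,x^wt^my^q\equiv 1+(\bO t+\bS t^4)\,y+\bS t^2y^2\pmod{t^8}.
$$
There is a morphism $\cD\to\cE$ which is bijective in depth $\le5$ and surjective in depth $6$.
\end{theorem}

This falls short of conjecture \ref{conj}, even on the motivic side. Nothing is proved
in depth $\ge8$, and $\cD$ is not determined in depths $6$ and $7$. The depth four
hypothesis in d) is not proved here; for it see [G3, theorem 5.7].

\medskip
{\bf 4. The method}. In place of the Voronoi complex we use the complex of all finite
configurations of lattice vectors. Its indecomposables give a Lie coalgebra $\cL$ which
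receives a map from the modular complex (section 2). The main step, in section 3, is
that in low degrees only configurations coming from graphs matter. In section 4 we
deduce that the map to $\cL$ is onto in rank $\le6$. Section 5 calculates the group
cohomology which we need, and section 6 proves the theorems.

Several tools are borrowed. The Steinberg algebra and its Koszul dual were studied over
fields in [MNP], [MPW]. The analogue of $\cL$ over a field, and the idea of lemma
\ref{thin}, are in [CRR]. Induction on the values of a linear functional is used in
[AR] and [BMPSW]. The sum over triangulations is from [G2], the reduction to
$3$-connected graphs is modelled on [W], and the coproduct in section 5 is from [AMP].
The separation of cuspidal supports is used for trivial coefficients in [De].

\section{Configurations and the modular complex}

All complexes are over $\Q$, and $L$ is a lattice of rank $m$.

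\medskip
{\bf 1. The complex of configurations}. A {\it line} is a primitive vector up to sign.
A {\it configuration} is a finite set $S$ of lines spanning $L\otimes\Q$. Its
{\it corank} is $|S|-m$. Take the exterior algebra on symbols $(u)$, one for each line,
with the differential given by $d(u)=1$. Let $P(L)$ be its quotient by the monomials
which do not span, graded by corank. This is a resolution of the Steinberg module
$\St(L)$ [LS1]. It is projective over $\Q[GL(L)]$, since configurations have finite stabilizers.

Call $S$ {\it decomposable} if $S\subset L_1\cup L_2$ for a nontrivial splitting
$L=L_1\oplus L_2$. Let $C(L)$ be the quotient of $P(L)$ by the decomposable
configurations. The projectors of two such splittings commute, so each $S$ has a
unique finest one. Hence, as a vector space,
\begin{equation}\label{free}
P(L)=\bigoplus_{L=L_1\oplus\dots\oplus L_l}C(L_1)\otimes\dots\otimes C(L_l),
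\end{equation}
the sum being over unordered splittings. Set $\cL(L)=H_{m-1}(C(L))$.

Suppose that $C$ has no other homology in ranks $\le m$. Filtering (\ref{free}) by $l$,
we get a Lie cobracket $\delta$ and an exact sequence
\begin{equation}\label{res}
0\to\cL(L)\stackrel{\delta}{\to}(\Lambda^2\cL)(L)\to\dots\to(\Lambda^m\cL)(L)\to\St(L)\to0 .
\end{equation}
Here the exterior powers are sums over splittings, as in (\ref{free}).

\medskip
{\bf 2. The map from the modular complex}. We keep this assumption. The first term
$M(L)$ of the modular complex [G1, s.~4] has a generator $[v_1,\dots,v_m]$ for each basis
of $L$. View it as a closed polygon with sides $v_0,\dots,v_m$, where $\sum v_i=0$.
The polygon with vertices $0,u_1,\dots,u_m$ is written $[u_1:\dots:u_m]$. One imposes
the shuffle relations in the $v_i$ and in the $u_i$. They imply dihedral symmetry and
invariance under $-1$. The cobracket, with a cyclic sum over $v_0,\dots,v_m$, is
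\begin{equation}\label{cob}
\partial[v_1,\dots,v_m]=-\sum_{\rm cyclic}\ \sum_{k=1}^{m-1}[v_1,\dots,v_k]\wedge[v_{k+1},\dots,v_m].
\end{equation}

Define elements of $P(L)$ by $\tau[v]=-(v)$ and
$$
\tau[v_1,\dots,v_m]=-(v_1+\dots+v_m)\sum_{k=1}^{m-1}\tau[v_1,\dots,v_k]\,\tau[v_{k+1},\dots,v_m].
$$
There is one monomial for each triangulation of the polygon. At any inner vertex of the
dual tree, it is the product of the odd monomials of the three branches, in cyclic order.
So $\tau$ is cyclically invariant. In $d\tau$, the removal of a diagonal cancels against
the same term of the flipped triangulation. The removal of the sides gives (\ref{cob}).
Since $\delta$ is injective, induction on the rank shows that $\tau$ kills the relations.
So it defines a morphism of Lie coalgebras $\tau:M\to\cL$.

\begin{theorem}\label{mod}
a) If $m\le7$, the homology of $C(L)$ is concentrated in corank $m-1$.

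b) If $m\le6$, the map $\tau:M(L)\to\cL(L)$ is surjective.

c) If $m\le5$, every $GL(L)$-equivariant map from $M(L)$ to homogeneous polynomials of
positive degree on $L\otimes\Q$ vanishes on $\ker\tau$.
\end{theorem}

We use induction on $m$. In s.~2.3 we deduce a) from b) in smaller ranks.
In section 4 we deduce b) and c) from a).

\begin{lemma}\label{thin}
a) For a fixed basis, the span of the $[v_{\sigma(1)},\dots,v_{\sigma(m)}]$ has dimension
$(m-1)!$, and $\tau$ is injective on it. The same holds for the
$[u_{\sigma(1)}:\dots:u_{\sigma(m)}]$.

b) Let $0\ne\psi\in L^*$, and let $z\in\cL(L)$ be represented by a cycle whose lines satisfy
$|\psi|\le1$. Then $z$ is a combination of elements $\tau[u_1:\dots:u_m]$, where the $u_i$
are lines of this cycle and $\psi(u_i)=1$.
\end{lemma}

{\bf Proof}. The iterated cobracket is injective. It has one component for each unordered
basis of lines, with values in the $(m-1)!$-dimensional space of orderings modulo shuffles.
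By (\ref{cob}), the component of $\tau[v_1,\dots,v_m]$ at $\{v_i\}$ is the word
$\pm v_1\cdots v_m$. The component of $\tau[u_1:\dots:u_m]$ at $\{u_i\}$ is
$\pm u_1\cdots u_m$, and all its other components involve some $u_i-u_j$. This gives a).

For b) it remains to show that $z$ is determined by its components at bases with no
line in $\ker\psi$. Pair $z$ with Lie monomials in the lines of a basis. By (\ref{res})
in rank two, we may use inside any monomial the relation $\sum_{u'}[u',u]=0$, where $u'$
runs over the lines which complete $u$ to a basis of a fixed plane. If
$\psi(h)=0\ne\psi(u)$, this expresses $[h,u]$ through lines outside $\ker\psi$. By the Jacobi
identity and induction on the length, the same is then possible for every monomial
with at least one line outside $\ker\psi$. $\square$

\medskip
{\bf 3. Slabs}. Fix a primitive $\phi\in L^*$. A {\it slab of level} $R\ge0$ is a set $E$ of
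lines which contains all lines with $|\phi|<R$ and none with $|\phi|>R$. Its
configurations span a subcomplex $C(E)$, which is zero if $R=0$. A slab meets a direct
summand of $L$ in a slab or in the set of all its lines.

A {\it pivot} is a vector $v\in E$ with $\phi(v)=R>0$ which is not the midpoint of two
other such vectors. A finite nonempty set of vectors of level $R$ contains a pivot.
Passing to direct limits, we see that a homology group vanishes for $C(L)$ and for all
$C(E)$ once it vanishes for all $C(E)/C(E-v)$ with $v$ a pivot.

Fix $E$ and $v$, and let $\pi:L\to\overline L=L/\Z v$. For a direct summand
$B\subset\overline L$, let $N(B)$ be spanned by the configurations $S\subset E$ in
$\pi^{-1}B$ which contain $v$ and have indecomposable image in $B$. The differential
discards all terms which violate these conditions. The decomposable $S$ among these are
of the form $v\oplus S'$. They span the subcomplex
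$$
N'(B)=\bigoplus_{\pi^{-1}B=\Z v\oplus B'}C(E\cap B').
$$
Set $K(B)=N(B)/N'(B)$. Any configuration containing $v$ is the union of the parts lying over
the indecomposable summands of its image. It is indecomposable exactly when all these parts
are. So $C(E)/C(E-v)$ has a finite filtration with associated graded
\begin{equation}\label{gr}
\bigoplus_{\overline L=B_1\oplus\dots\oplus B_l}K(B_1)\otimes\dots\otimes K(B_l).
\end{equation}
Every line of $B$ has a lift in $E$, and its finite nonempty sets of lifts are the faces of
a simplex. Hence the projection $N(B)\to C(B)$ is a quasi-isomorphism.

\medskip
{\bf Proof of theorem \ref{mod} a)}. We prove it for all slabs as well. Let $B$ have rank
$r<m$. By induction, $N'(B)$ and $C(B)$ have homology only in corank $r-1$, and
$\cL(B)$ is spanned by polygons. Lift the vertices of a polygon $[u_1:\dots:u_r]$ to
vectors with $0\le\phi<R$. All sides and diagonals of the lifted polygon lie in $E$. So
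$H_{r-1}(N'(B))\to\cL(B)$ is onto, and $K(B)$ has homology only in corank $r$.
Now use (\ref{gr}). $\square$

\section{Reduction to cographic configurations}

{\bf 1. The statement}. We refer to [O] for matroids. A configuration is {\it unimodular} if
every $\Q$-basis in it is a $\Z$-basis. It is {\it cographic} if it is the set of edge
classes of a graph $\Gamma$ under an isomorphism $H^1(\Gamma,\Z)\cong L$. Equivalently, it is
unimodular and its matroid is cographic. This class is closed under minors, direct sums and
parallel connections. So the constructions of s.~2.3, including (\ref{gr}), have
cographic versions $C^{\co}$, $N^{\co}$, $K^{\co}$. Set $C^{\rel}=C/C^{\co}$.

\begin{theorem}\label{cog}
Let $m\le6$. Then $H_i(C^{\rel}(E))=0$ for $i\le4$ and every slab $E$, and
$H_i(C^{\rel}(L))=0$ for $i\le5$.
\end{theorem}

The proof takes the rest of this section. Assume the theorem in smaller ranks, and fix
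$E$, $v$ and $B$ as above, so that $B$ has rank $\le5$. Let $J(B)$ be the cone of
$N^{\co}(B)\to C^{\co}(B)$. Apply the inductive hypothesis to $N'(B)$ and to $C(B)$. It shows
that $H_i(K(B)/K^{\co}(B))$ is a quotient of $H_i(J(B))$ for $i\le5$.

We shall prove that $H_i(J(B))=0$ for $i\le4$. Since $K^{\co}$ vanishes in corank $0$, the
terms of (\ref{gr}) with $l\ge2$ then have no relative homology in degrees $\le5$. This
gives the first assertion. It also gives a surjection, natural in $E$,
\begin{equation}\label{five}
H_5(J(\overline L))\longrightarrow H_5\bigl(C^{\rel}(E)/C^{\rel}(E-v)\bigr).
\end{equation}

\medskip
{\bf 2. The fibres}. Split $L=\overline L\oplus\Z v$, and let $\theta$ be the restriction of
$\phi/R$ to $B$. For a primitive $u\in B$ let $I(u)$ be the convex hull of the integers $j$
with $u-jv\in E$. As $v$ is a pivot, $I(u)$ has length $0$ or $1$, and it contains $\theta(u)$.

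Let $\Sigma$ be an indecomposable cographic configuration in $B$, of corank $c$. The
generators of $N^{\co}(B)$ over $\Sigma$ are the cells of a subcomplex
$$
\Phi(\Sigma)\subset\prod_{u\in\Sigma}I(u)
$$
of a cube. An element $u$ is {\it moving} on a face if its coordinate is not constant,
that is, if both its lifts are present. Filtering by $c$ gives a spectral sequence
$$
{\bf E}^1_{c,j}=\bigoplus_{\Sigma}\widetilde H_j(\Phi(\Sigma))\ \Longrightarrow\ H_{c+j+1}(J(B)).
$$
Here $d^1$ is the signed sum of the projections $\Phi(\Sigma)\to\Phi(\Sigma-u)$ with
$\Sigma-u$ indecomposable. We shall show that ${\bf E}^2_{c,j}=0$ for $c+j\le4$, apart
from some explicit classes in ${\bf E}^2_{2,2}$.

Choose signs on a circuit $Z\subset\Sigma$ so that its vectors have sum zero. The
{\it holonomy} along $Z$ of a point $x$ of the cube is $\sum_{u\in Z}x_u$. A face gives
a unimodular configuration exactly when all holonomies on it lie in $[-1,1]$. Call
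$x$ {\it flat} if all its holonomies vanish. The point $\theta$ is flat, so by total
unimodularity there is a flat vertex $\lambda$. It represents $v\oplus\Sigma$, and thus
lies in $\Phi(\Sigma)$.

\begin{lemma}\label{crit}
A unimodular face $S$ of dimension $j$ is cographic if $c+j\le3$, or if $c+j=4$ and
$j\ge1$. Suppose that $c+j=5$, $j\ge2$ and $S$ is not cographic. Then $S-v$ is the graphic
matroid of a subdivided $K_{3,3}$ with vertices $a_i,b_i$, the edge $v$ joins $a_1$ to $a_2$,
and each moving element is a path $a_1b_ia_2$. In particular, any two moving elements
lie in distinct series classes of $\Sigma$, both of size $\ge2$, whose union is a circuit.
\end{lemma}

{\bf Proof}. The corank of $S$ is $c+j$, and each moving element gives a triangle through
$v$. A regular matroid of corank $\le5$ which is not cographic has a $K_{3,3}$-minor, by
Tutte's theorem. In corank $4$ it is a subdivided $K_{3,3}$ up to coloops, since the dual of
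$K_{3,3}$ is a maximal regular matroid of rank $4$. So it has no triangle. In corank $5$
it becomes such a matroid after one deletion. This deletion must destroy all triangles, so
it removes $v$. There are no coloops, as $\Sigma$ is indecomposable. Two moving
elements give a $4$-cycle, and $v$ is a sum of two of its edges. These edges are
adjacent, for otherwise $S$ would have a minor with seven lines in rank three. $\square$

\medskip
A {\it move} at a vertex $x\in\Phi(\Sigma)$ replaces one coordinate $x_u\ne\lambda_u$ by
$\lambda_u$. The {\it link} of $x$ consists of the sets of moves which span a face of
$\Phi(\Sigma)$ at $x$. If we add the vertices in order of distance from $\lambda$, each
one attaches a cone on its link.

\medskip
{\bf 3. The rows $j\le1$}.

\begin{lemma}\label{low}
All $\Phi(\Sigma)$ are connected. One has ${\bf E}^1_{c,1}=0$ for $c\le2$, and
${\bf E}^2_{3,1}=0$.
\end{lemma}

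{\bf Proof}. Represent a vertex $x\ne\lambda$ by a graph $\Gamma\cup v$. Then $\Gamma$ is
$2$-connected, has $c+1$ vertices, and represents $\Sigma$. The moves form a set $D$ of
edges. The functional which vanishes on the lifts chosen by $\lambda$ and equals $1$ on
$v$ orients $D\cup v$ as a union of directed cycles. Let $v$ go from $t$ to $s$. Let
$X\subset D$ be the edges leaving $s$, and $Y\subset D$ those entering $t$. Sliding an end of
$v$ along such an edge performs the move. Sliding both ends along distinct edges of $X$
and $Y$ sweeps out a square of $\Phi(\Sigma)$.

If $s\ne t$, then $X$ and $Y$ are nonempty and lie in one component of the link. If $s=t$,
then $x$ is flat, and the loop $v$ may be put at any vertex. In that case all of $D$ is in
the link, and consecutive edges are adjacent. So all links are nonempty, and
$\Phi(\Sigma)$ is connected.

Let $c\le3$. Suppose that $s\ne t$ and that an edge $p\to q$ outside $X\cup Y$ is in the
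link. The circuits of $\Sigma$ are the minimal cuts of $\Gamma$, which include the vertex
stars. So $s,t,p,q$ are distinct. After the move, the flow across the cut $\{s,q\}|\{t,p\}$
is $2$, so this cut is not minimal. By symmetry, assume $s$ and $q$ are not adjacent. The
Whitney twist of $q$ about $\{t,p\}$ puts our edge in $Y$ and preserves $X$. Thus the link is connected.

If $s=t$, the link is connected unless $D$ is supported on two disjoint pairs of vertices.
If $\Gamma$ has two nonadjacent vertices, a Whitney twist makes $D$ connected. Since
$\Gamma$ has at most $8$ edges, one case remains. In it $\Gamma$ is $K_4$ with two opposite
edges doubled, and $D=\{a,a',b,b'\}$ consists of the two pairs.

Then $H_1(\Phi(\Sigma))$ is spanned by the difference of the paths $aa'bb'$ and $bb'aa'$ from
$x$ to $\lambda$. Add the line $e$ which makes a triangle with $a,a'$ and is parallel to this
series class. Choose $\lambda$ to come from a flat vertex for $\Sigma+e$. The loop lifts with
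constant coordinate $\lambda_e$, because each of its edges has a flat end. The
indecomposable facets of $\Sigma+e$ other than $\Sigma$ contain a triangle. So they are not
of the exceptional shape and have $H_1=0$. Hence the loop is in the image of $d^1$. $\square$

\medskip
{\bf 4. Generators in the row $j=2$}. If $c=1$, then $\Sigma$ is a circuit $Z$ and
$\dim\Phi(Z)\le2$. If $c=0$, the fibre is a point or a segment. So only ${\bf E}^2_{1,2}$ and
${\bf E}^2_{2,2}$ remain.

A $4$-face whose centre $o$ is flat meets $\Phi(Z)$ in a $2$-sphere, a rhombic dodecahedron.
We denote this sphere by $o$ too. Call a $5$-face {\it essential} if it contains such a
$4$-face; it then contains five.

\begin{lemma}\label{circ}
The spheres $o$ span $H_2(\Phi(Z))$. Each essential $5$-face gives a relation
$\sum_{i=1}^5\pm o_i=0$, and these span all relations.
\end{lemma}

{\bf Proof}. The link of a flat vertex is a complete bipartite graph, and that of any other
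vertex is a complete graph. Their $4$-cycles, respectively triangles, are the links
of spheres spanned by moves. So the spheres span.

Let $f\le6$ be the dimension of the cube, and $r$ the number of coordinates of a flat
vertex which are at their upper ends. Up to symmetry, spheres occur for
$(f,r)=(4,2),(5,2),(6,2),(6,3)$, and their numbers are $1,5,15,30$. The Euler characteristic
and lemma \ref{low} give $\dim H_2=1,4,10,19$. The second case yields the relation, and
by symmetry its coefficients are $\pm1$. In the last two cases there are $6$ and $12$ essential
faces. Each sphere lies in two of them, and the resulting graph is connected. So the relations
have rank at least $5$ and $11$. $\square$

\medskip
If $c=2$, then $\Sigma$ consists of three series classes, which we call {\it strands}.
Orient them so that their sums agree. The {\it height} of a strand is the sum of its
coordinates. Unimodularity means that the three heights differ by at most $1$. Consider the
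following spheres in $\Phi(\Sigma)$, each lying in a face with flat centre. The type lists
the numbers of moving elements in the strands $X,Y,W$.

\begin{itemize}
\item Types $(2,2,0)$ and $(4,0,0)$: a sphere of the circuit $X\cup Y$, with $W$ constant.
\item Type $(3,1,1)$: multiply the middle hexagon of the $3$-cube of $X$ by a monotone edge path
across the square of $Y,W$. Close the bottom and the top of this cylinder by the lower and
upper halves of the boundary of the $3$-cube.
\item Type $(1,1,1)$: the boundary of the $3$-face.
\end{itemize}

\begin{lemma}\label{theta}
These spheres span $H_2(\Phi(\Sigma))$.
\end{lemma}

{\bf Proof}. By lemma \ref{crit}, the only unimodular faces outside $\Phi(\Sigma)$ are
$3$-faces of type $(1,1,1)$. So we may work with all unimodular faces. We must show that $H_1$ of the
link of each vertex $x$ is spanned by links of spheres spanned by moves at $x$.

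Choose $\lambda$ with the least possible common height, and call this height $0$. Write
$X^-$ and $X^+$ for moves which lower and raise the height of $X$. The height of $X$ at $x$ is
the number of moves $X^-$ minus the number of moves $X^+$. By the choice of $\lambda$, some
strand has no raising moves. There are three cases for the heights of $X,Y,W$.

{\it Heights $(k+1,k,k)$.} The link has vertices $X^-,Y^+,W^+$. All pairs are adjacent except
$Y^+Y^+$ and $W^+W^+$, and the triangles $X^-Y^+W^+$ are filled. If there is no move
$X^-$, then $H_1$ is spanned by cycles $Y^+W^+Y^+W^+$, which come from type $(2,2,0)$.
Otherwise $k\ge0$, and $H_1$ is spanned by triangles $X^-X^-X^-$ and $X^-X^-Y^+$, up to
exchanging $Y$ and $W$. For the latter there is a move $Y^-$, giving type $(2,2,0)$. For the
former, if $k=0$ there is a move $X^+$, giving type $(4,0,0)$. If $k\ge1$ there are moves
$Y^-,W^-$, giving type $(3,1,1)$.

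{\it Heights $(k-1,k,k)$.} Here $k\ge0$, and the link is as before with the signs reversed.
The $4$-cycles again come from type $(2,2,0)$. A triangle $X^+X^+X^+$ is completed by a move
$X^-$ to type $(4,0,0)$. A triangle $X^+X^+Y^-$ is completed by $Y^+$ to type $(2,2,0)$ if $k=0$,
and by $X^-,W^-$ to type $(3,1,1)$ if $k\ge1$.

{\it Heights $(k,k,k)$.} Let $W$ have no raising moves. Two moves are adjacent if they have
opposite signs in one strand or equal signs in different strands. If $k\ge1$, the lowering
moves span a join of three nonempty sets, which is simply connected. Then $H_1$ is spanned by
cycles $X^+Y^+Y^-X^-$, of type $(2,2,0)$, and by cycles $X^+X^-Y^-X^-$ and $Y^+Y^-X^-Y^-$, of
type $(3,1,1)$. If $k=0$, then $W$ has no moves. If both $X$ and $Y$ have moves, the cycles
$X^+Y^+Y^-X^-$ span $H_1$. If only one has, we use type $(4,0,0)$. $\square$

\medskip
{\bf 5. The differential in the row $j=2$}. A {\it chord} of a circuit $Z$ is the sum of a subset
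$U\subset Z$ with $2\le|U|\le|Z|-2$. We denote it by $U$, and write $o(U)=\sum_{u\in U}o_u$.
The chord is {\it good} for a sphere $o$ if $o(U)\in I(U)$. It is {\it balanced} if $U$
contains two of the four moving elements. A balanced chord defines one of the three
pairings of these elements.

\begin{lemma}\label{bal}
For every sphere $o$, at least two pairings are defined by good balanced chords.
\end{lemma}

{\bf Proof}. Put $\epsilon=\theta-o$. Then $\sum\epsilon_u=0$, with $|\epsilon_i|\le\frac12$ on the
moving elements $1,\dots,4$ and $|\epsilon_u|\le1$ on the others. A balanced chord with
$|\epsilon(U)|<1$ is good. Suppose the pairing $12|34$ fails. Up to sign,
$\epsilon_1=\epsilon_2=-\frac12$. If a nonmoving $u$ had $\epsilon_u>0$, then $\{1,2,u\}$ would be
good. So $\epsilon_3=\epsilon_4=\frac12$, and $\{1,3\}$ and $\{1,4\}$ are good. $\square$

\medskip
By lemma \ref{crit}, all unimodular faces over $Z+U$ are cographic. The fibres of
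$\Phi(Z+U)\to\Phi(Z)$ are therefore intervals, points or empty. As $\dim\Phi(Z)\le2$, this map is
injective on $H_2$. If $U$ is good for $o$, one of the spheres of s.~3.4 lies over $o$.
Denote its class by $[o,U]$, so that $d^1[o,U]=o$. By lemma \ref{bal} we get
${\bf E}^2_{1,2}=0$. This proves that $H_i(J(B))=0$ for $i\le4$.

We now calculate in $G={\bf E}^1_{2,2}/d^1{\bf E}^1_{3,2}$. Each relation below is obtained by
lifting a sphere to some $\Phi(\Sigma+e)$ with constant coordinate $x_e$.

{\it Type $(1,1,1)$.} If the $3$-face is not cographic, it is the graph of lemma \ref{crit}.
The functional $\phi/R$ is a potential on this graph, with values $0,1$ at $a_1,a_2$. The three
$b_i$ have potentials in $[0,1]$. So some edge $e=b_ib_j$ has $|\phi(e)|<R$ and lies in $E$.
Add it. Deleting any edge other than $v,e$ now leaves a planar graph. So the boundary of the
lifted $3$-face lies in $\Phi(\Sigma+e)$, and $d^1$ sends it to our sphere. Thus these spheres vanish in
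$G$, and so does every $2$-cycle contained in a $3$-face.

{\it Type $(2,2,0)$.} Let $o$ be the sphere of $Z=X\cup Y$. Take a good balanced chord $U$ whose
pairing is not $X|Y$, and put $x_U=o(U)$. Every circuit of $\Sigma+U$ through $U$ has two moving
elements, so the lift is unimodular. It is cographic by lemma \ref{crit}, since $\Sigma+U$ is a
subdivided $K_4$. Deleting a moving element sends the sphere into a $3$-face. Deleting
an element from a series class of size $\ge2$ gives a decomposable configuration.
So our sphere is zero in $G$ if $|W|\ge2$, and it equals $[o,U]$ if $|W|=1$. By lemma \ref{bal},
all good balanced chords of $o$ give the same class $[o]\in G$.

{\it Types $(3,1,1)$ and $(4,0,0)$.} Let $|W|\le|Y|$, and let $o$ be the image of the sphere in
$\Phi(X\cup Y)$. Suppose there is a good balanced chord $U\subset X$. The sphere lifts as before.
Lemma \ref{crit} applies because $Y$ and $W$ never move on the same square. Again the class is
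zero if $|W|\ge2$, and it is $[o]$ if $|W|=1$.

If $|W|=1$, such a $U$ exists by lemma \ref{bal} for the circuit $X\cup W$. If $|W|\ge2$, then
$|\Sigma|\le7$ forces the strands to have sizes $3,2,2$. If no pair in $X$ is good, then
$\theta$ is at the lower ends of all three intervals of $X$, or at the upper ends of all three.
So its height differs from that of the centre by $\frac32$. This forces all seven intervals to have
length $1$, with $\theta$ at the same end of each. In particular $\theta$ is integral on $B$.
We call this class {\it exceptional of the first kind}.

By lemmas \ref{circ} and \ref{theta}, ${\bf E}^2_{2,2}$ is spanned by these exceptional
classes and by the sums $\sum\pm[o_i]$ attached to essential $5$-faces. Such a sum is zero if one
chord $U$ is good for all five $o_i$, because $H_2(\Phi(Z+U))$ injects into $H_2(\Phi(Z))$.

Shift the coordinates, and reverse $Z$ if necessary, so that the five moving coordinates run
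over $[0,1]$, the sixth (if any) is $0$ on the face, and flat points have sum $2$. A chord is
good for all five spheres if it consists of two moving elements and $I(U)=[0,1]$, or of three and
$I(U)=[1,2]$. Let $\theta_1\le\dots\le\theta_5$ be the moving coordinates of $\theta$. Their sum
lies in $[1,3]$. Suppose some $\theta_i$ is not an integer.
\begin{itemize}
\item If $\theta_1+\theta_2=0$, take $U=\{1,i\}$.
\item If $0<\theta_1+\theta_2<1$, take $U=\{1,2\}$.
\item If $\theta_1+\theta_2\ge1$, then $1<\theta_1+\theta_2+\theta_3\le\frac95$; take $U=\{1,2,3\}$.
\end{itemize}
So the sum vanishes unless $\theta$ is integral on $B$. In that case we call it
{\it exceptional of the second kind}.

\medskip
{\bf 6. End of the proof of theorem \ref{cog}}. For $B=\overline L$, the functional $\theta$ is
integral only if $R=1$. For a finite set $T$ of vectors with $\phi=1$, let $H(T)$ be
$H_5(C^{\rel}(E))$, where $E$ consists of $T$ and all lines in $\ker\phi$. By (\ref{five}), the images of
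the groups $H(T)$ span $H_5(C^{\rel}(L))$.

The {\it support} of an exceptional class is the set $T_0$ consisting of $v$ and the following vectors
of level one. For the first kind, take the lifts of the seven elements; then $|T_0|=8$. For the
second kind, take the lifts which occur in the $5$-face; then $|T_0|$ is $6$ or $7$. The class is
already defined for $T_0$, and it lifts to $H(T_0)$ by the first assertion of the theorem. Removing
pivots one at a time, we see that $H(T)$ is spanned by such lifts with $T_0\subset T$.

We show by induction on $|T_0|$ that these lifts vanish in $H_5(C^{\rel}(L))$. We shall find a
vector $p$ of level one, lying over a chord, whose addition kills the class in ${\bf E}^2_{2,2}$.
The vector $v$ remains a pivot. The image of the lift in $H(T_0+p)$ then comes from $H(T_1)$, where
$T_1=T_0-v+p$. So it suffices to check that $T_1$ is not itself a support.

For the first kind, $T_0$ consists of $v$ and vectors $p_1,\dots,p_7$, with the relations
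$$
p_1+p_2+p_3-v=p_4+p_5=p_6+p_7 .
$$
Take $p=p_1+p_2-v$, which makes a pair in $X$ good. Every vector of a support of size $8$ occurs
in a linear relation. In $T_1$ the vector $p_1$ does not.

For the second kind, between one and three of the $\theta_i$ equal $1$. Choose three moving elements
on which $\theta$ is not constant. Let $p_1,p_2,p_3$ be their lifts of level one, the first two having
equal $\theta$. Then $p=p_1+p_2-p_3$ makes the interval of this triple equal to $[1,2]$. The set
$T_1$ satisfies a four-term relation. In a support of size $6$ or $7$, every relation has at least five
terms. The theorem is proved. $\square$

\section{The modular complex in ranks at most six}

We prove theorem \ref{mod} b) and c), assuming a). For $m\le2$ the map $\tau$ is bijective by theorem
\ref{cog}, so let $m\ge3$.

\medskip
{\bf 1. Reduction to $3$-connected configurations}. Let $S$ be indecomposable and unimodular. A line
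$e$ is a {\it hinge} of $S$ if $S\subset L_1\cup L_2$, where $L_1+L_2=L$, $L_1\cap L_2=\Z e$, and both $L_i$
have rank $\ge2$. The configuration $S\cup e$ is then a parallel connection, so it is cographic, graphic
or planar if $S$ is. Hinges of $S$ remain hinges of its subconfigurations. The configurations without hinges
are the $3$-connected ones. A circuit with noncrossing chords is called {\it outerplanar}.

Let $F\subset C(L)$ be spanned by a family of unimodular configurations which is closed under taking
indecomposable subconfigurations and under adding hinges. We also allow $F=C(\Delta)$, where $\Delta$ is a root
system of type $A_m$ generating $L$. Let $F^o$ be the outerplanar subcomplex of $F$, and $F^3$ its
$3$-connected quotient.

\begin{lemma}\label{tutte}
The map $F/F^o\to F^3$ is a quasi-isomorphism. The homology of $F^o$ lies in corank $m-1$ and is
spanned by the cycles $\tau[v_1,\dots,v_m]$ contained in $F$.
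\end{lemma}

{\bf Proof}. Let the {\it core} of $S$ be what remains after deleting the elements which are hinges. It
can only shrink under $d$, so we may filter by its size. Use the canonical decomposition of a connected
matroid into a tree of circuits, parallel classes and $3$-connected pieces [O, s.~8.3]. The configurations
with a given core are obtained from it by adding any set of the lines along which the pieces are glued, and
any noncrossing chords of the circuit pieces. In $C(\Delta)$ only chords which are roots are allowed; the gluing
lines are roots. If the tree has an edge, the graded piece is a cone, and so it is acyclic. Otherwise the core is a
circuit or is $3$-connected.

In $C(\Delta)$ a circuit gives the complex of diagonals of a polygon, whose homology is spanned by $\tau$. In the
other case it gives the complex of trees with $m+1$ leaves. Its homology lies in corank $m-1$ and has dimension
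$(m-1)!$ [RW]. By lemma \ref{thin} a) the polygons span it. $\square$

\medskip
{\bf 2. Proof of theorem \ref{mod} b)}. By theorem \ref{cog}, $H_{m-1}(C^{\co})$ maps onto $\cL(L)$.
For $0\ne\psi\in L^*$, let $F_\psi$ be spanned by the cographic $S$ such that $|\psi|\le1$ on $S$ and on the
hinges of all its indecomposable subconfigurations. Deleting a hinge preserves indecomposability, so this
family is closed under adding hinges. By lemma \ref{tutte}, every cycle of $F^3_\psi$ of corank $m-1$ lifts to
$F_\psi$. By lemma \ref{thin} b), the lift lies in the image of $\tau$. It therefore suffices to show that
such cycles span all cycles of $(C^{\co})^3$ of corank $m-1$.

Suppose $\psi$ is a triangle in the graph of $S$. Then $S\in F_\psi$. Indeed, a hinge not in $S$ is a signed
sum of distinct elements from either of its two sides, and one side contains at most one edge of the triangle.

A $3$-connected cographic configuration of corank $c$ comes from a simple graph with $c+1$ vertices and $m+c$
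edges. For $c\le m-1\le5$ this leaves $(m,c)=(5,4),(6,4),(6,5)$. In the first and last cases the graph has
$9$ edges on $5$ vertices or $11$ edges on $6$ vertices, so it has a triangle. This settles $m\le5$.

For $(m,c)=(6,4)$ the graph is $K_5$. A graph with $c=5$ has nonzero boundary only if it arises by splitting a
vertex of $K_5$. Its boundary then has just one term, since all its other edges lie in triangles. So the cycles are
spanned by single graphs and by differences of two splittings of the same $K_5$. For a difference, take a triangle
of $K_5$ which avoids both split vertices. $\square$

\medskip
{\bf 3. Proof of theorem \ref{mod} c)}. Let $C^{\rm gr}\subset C(L)$ be the sum of all $C(\Delta)$, and let
$C^{\rm pl}=C^{\rm gr}\cap C^{\co}$ be its planar part. We first lift the map $H_{m-1}(C^{\rm gr})\to\cL(L)$ to
an equivariant map $\rho$ with values in $M(L)$.

Write $\Delta=\{\pm u_i,\,u_i-u_j\}$, and apply lemma \ref{thin} with $\psi(u_i)=1$. A class in
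$H_{m-1}(C(\Delta))$ has the same image in $\cL(L)$ as a unique combination of the
$[u_{\sigma(1)}:\dots:u_{\sigma(m)}]$. This defines $\rho$ on $\bigoplus H_{m-1}(C(\Delta))$. By Whitney's
theorem, $\bigoplus C(\Delta)\to C^{\rm gr}$ is bijective on $3$-connected quotients. By lemma \ref{tutte} it
is therefore onto on $H_{m-1}$, and the kernel is spanned by relations between polygons with a common set of
sides. By lemma \ref{thin} a) these relations hold in $M(L)$. So $\rho$ descends.

The polygons are planar, so $\rho$ maps $H_{m-1}(C^{\rm pl})$ onto $M(L)$. For $m\le5$, theorem \ref{cog} gives
$H_{m-1}(C^{\co})=\cL(L)$. Hence $\ker\tau$ is a quotient of $H_m(C^{\co}/C^{\rm pl})$. By lemma \ref{tutte}, this
group is calculated by nonplanar $3$-connected graphs. It is zero for $m\le4$. For $m=5$ there are no such graphs
of corank $4$. In corank $5$ there is only $K_{3,3}$ with an extra edge $a_1a_2$. Its configuration is
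$$
S=\{x_j,\ y_j,\ z_j\ (j=1,2,3),\quad x_1+x_2+x_3\},\qquad x_j+y_j+z_j=0,\quad z_1+z_2+z_3=0 .
$$
So $\ker\tau$ is generated as a $GL(L)$-module by the image of the class $[S]$.

Let $g_i$ be the involution which sends $x_i$ to $-x_i$ and exchanges $x_j$ with $z_j$ for $j\ne i$. The configuration
$S\cup\{x_2+x_3\}$ comes from splitting the vertex $a_1$. Exactly two of its facets are nonplanar and $3$-connected.
They omit $x_2+x_3$ and $z_1$, and they are $S$ and $g_1S$. Indeed, of the other nine edge contractions, three create
a double edge and six give planar graphs. Thus $g_1$, and likewise $g_2$, fixes $[S]$ up to sign.

The product $g_1g_2$ fixes $x_3,z_3$ and sends $x_1,\,x_2,\,z_2$ to $-x_2-x_3,\ -z_2,\ x_1-z_3$. Its cube sends them to
$x_1+y_3,\ x_2-y_3,\ z_2+y_3$, and so is a transvection along $y_3$. A polynomial which it fixes up to sign is constant in
the direction $y_3$. By the symmetries of $S$, the polynomial attached to $[S]$ is constant in all the directions
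$x_j,y_j$. These span $L$, so it is zero. $\square$

\section{Cohomology of $GL_m(\Z)$ and the Lie coalgebra $\cE$}

{\bf 1. Coefficients in symmetric powers}. Put $h_{0,0}=1$ and
$$
h_{w,m}=\sum_j\dim H_j\bigl(GL_m(\Z),\St\otimes\Sym^{w-m}\Q^m\bigr)\,y^{m-j}.
$$

\begin{proposition}\label{aut}
There is a polynomial $\nu$ in $y^{-1}$, without constant term, such that modulo $t^8$
$$
\sum h_{w,m}x^wt^m\equiv\Bigl(\sum h_{m,m}x^mt^m\Bigr)\bigl(1+\bO ty+\bS t^2y^2+\bS t^4y+\bS t^6\nu\bigr).
$$
\end{proposition}

{\bf Proof}. Let $m\le7$ and $k=w-m>0$. We may assume $k$ even, since $-1$ acts by $(-1)^k$. By Borel--Serre duality
[BS], the group $H_j$ above is $H^{\binom m2-j}(GL_m(\Z),V)$, where $V=\Sym^k\otimes\det^{m-1}$. By [F, theorem 18], this
is the $(\mathfrak{gl}_m,O_m)$-cohomology of $\mathcal A\otimes V$. Here $\mathcal A$ is the space of automorphic forms
on $GL_m(\Z)\backslash GL_m(\R)$. It is a direct sum of spaces $\mathcal A_\varphi$ over cuspidal supports $\varphi$ [FS].

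{\it The supports.} Up to a shift, $V$ has infinitesimal character $\{0,1,\dots,m-2,w-1\}$. The members of a
contributing support divide this set into subsets. Each subset is symmetric about its centre, by purity [C, lemma 4.9].
An algebraic cuspidal representation of level one and motivic weight $\le10$ is a character [CL, theorem F]. So each
subset with more than one element has diameter $\ge11$, and hence contains $w-1$. If it had three or more elements,
symmetry would give $w-1\le2(m-2)\le10$. So there are two possibilities. We divide each into three or fewer {\it blocks}.
\begin{itemize}
\item[i)] All members are characters. The blocks are $\{0,\dots,m-2\}$ and $\{w-1\}$.
\item[ii)] One member is a cusp form of weight $w-b\ge12$. The blocks are $\{0,\dots,b-1\}$, $\{b+1,\dots,m-2\}$ and
$\{b,w-1\}$. The size $a=m-2-b$ of the middle block is even.
\end{itemize}
The centres of the members increase strictly from block to block, since $(b+w-1)/2>5$. No two characters in
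different blocks differ by $1$.

{\it Separation of the blocks.} Let $P$ be the corresponding parabolic subgroup. We claim that the constant term induces
an isomorphism from $\mathcal A_\varphi$ to ${\rm Ind}_P\bigotimes_i\mathcal A_{\varphi_i}$, where the $\varphi_i$ are the
blocks. Give both sides Franke's filtration by exponents, which the map preserves. By [F, theorem 14], the graded pieces
are the modules ${\rm Ind}_Q(\Pi\otimes\mathbb C[\mathfrak a_Q])$, where $\Pi$ is a dominant twist of a discrete
representation of a Levi subgroup with the given support. A form is matched with its leading constant term along $Q$.
By [MW], each factor of $\Pi$ is supported on consecutive twists of one cuspidal representation. So it lies within
one block. Dominance puts these factors in the order of the blocks. Hence the two sides have the same graded pieces, and
by transitivity of constant terms the map identifies them. The claim follows.

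{\it The degrees.} Now apply Kostant's theorem, as in [BW, III.3.3]. Exactly one Weyl element contributes, the one which
puts the blocks in the order listed. The blocks of characters give the whole cohomology of their groups, since these
have no other supports.

In case i) its length is $m-1$, the dimension of the unipotent radical. The coefficients are $\det^{m-2}$ on $GL_{m-1}$
and an even character on $GL_1$. The contribution to $h_{w,m}$ is $y\,h_{m-1,m-1}$.

In case ii) its length is $ab+2b+a$, which is $a$ less than the dimension of the unipotent radical. The coefficients are
$\det^{b-1}$ on $GL_b$ and an even power of $\det$ on $GL_a$. Each eigenform gives one class in $H^1$ of $GL_2(\Z)$. So it
contributes
$$
h_{b,b}\sum_q\dim H^q(GL_a(\Z),\Q)\,y^{2-\binom a2+q}.
$$
For $a=0$ and $a=2$ the sum is $y^2$ and $y$. For $a=4$ only $q\le3$ occurs [LS2], and the sum is $\nu$. $\square$

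\medskip
{\bf 2. Proof of theorem \ref{coh}}. For $m\le7$ and $w>m$ set
$$
\cE_{w,m}=\cL(\Z^m)\otimes_{GL_m(\Z)}\Sym^{w-m}\Q^m .
$$
The same formula with $M$ in place of $\cL$ gives $\cD$, by [G1, theorem 1.2]. So $\tau$ induces a morphism
$\cD\to\cE$, and theorem \ref{mod} gives its stated properties.

Consider the commutative differential graded algebra
$$
A=\bigoplus_{m\ge0}P(\Z^m)\otimes_{GL_m(\Z)}\Sym\,\Q^m ,
$$
where corank $j$ has cohomological degree $m-j$. Let $A_0$ be its part of polynomial degree zero. The Poincar\'e series of
$H(A)$ and $H(A_0)$ are the two sums in proposition \ref{aut}.

As in [AMP], define $A\to A_0\otimes A$ by
$$
S\otimes f\longmapsto\sum_{L'}\pm(S\cap L')\otimes\bigl((S-L')\otimes f\ \bmod L'\bigr).
$$
Here $L'$ runs over the direct summands which are rationally spanned by $S\cap L'$, and the sign is that of the
reordering. This map commutes with $d$: an element removed from $S$ lies either in $L'$ or outside it. It is
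multiplicative, since for a decomposable $S$ each $L'$ decomposes accordingly.

Let $\overline H=H(A)\otimes_{H(A_0)}\Q$, and lift it to a graded subspace of $H(A)$. Then
$H(A_0)\otimes\overline H\to H(A)$ is onto. Its composition with the map $H(A)\to H(A_0)\otimes\overline H$ just
constructed is unitriangular with respect to the depth of the second factor. So $H(A)$ is free over $H(A_0)$.

By (\ref{free}), $A$ is the free graded commutative algebra on the coinvariants of $C(\Z^m)\otimes\Sym\,\Q^m$. Hence
$A'=A\otimes_{A_0}\Q$ is a derived tensor product, and $H(A')=\overline H$. Its Poincar\'e series is the second factor in
proposition \ref{aut}.

Pass to the minimal model $\Sym X$ of $A'$. Its differential is decomposable. By theorem \ref{mod} a), for $m\le7$,
$$
X^q_{w,m}=H_{1-q}\bigl(GL_m(\Z),\cL\otimes\Sym^{w-m}\Q^m\bigr).
$$
So $X^{>1}=0$, $X^1=\cE$, and the component $X^1\to\Lambda^2X^1$ of the differential is $\delta$.
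If $X^{\le0}$ vanishes in depths $<m$, then $X^q=H^q(A')$ in depth $m$ for $q\le0$. Proposition \ref{aut} now shows by
induction that $X^{\le0}=0$ in depth $\le5$, and that $X^0=0$ in depth $6$.

Therefore, in depth $\le7$, the ideal generated by $X^{\le0}$ lies in degrees $\le0$. It is a subcomplex, because there are
no decomposable elements of degree $1$. The quotient by it is the standard complex of $\cE$. Hence $H^q(\cE)=H^q(A')$ for
$q\ge1$. $\square$

\section{Applications to multiple $\zeta$-values}

{\bf 1. Proof of theorem \ref{main} b) and c)}. Put $y=-1$ in theorem \ref{coh} and compare with (\ref{BK}). We get
\begin{equation}\label{dimE}
\dim\cE_{w,m}=d_{w,m},\qquad m\le7 .
\end{equation}
This proves b).

Set $\mathfrak e=\cE^\vee$ and $\mathfrak d=\cC^\vee\subset\cD^\vee$. By theorem \ref{coh}, up to depth $7$ the Lie algebra
$\mathfrak e$ has generators in depths $1$ and $4$, and relations only in depth $2$. The homomorphism
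$\tau^*:\mathfrak e\to\cD^\vee$ is injective in depth $\le6$. In depth one all three Lie algebras coincide. This proves c).

\medskip
{\bf 2. The motivic Lie algebra}. We use the following known facts.

i) $\mathfrak d$ is the depth-graded of a free Lie algebra $\mathfrak g$ on generators $\sigma_3,\sigma_5,\dots$ of depth
one [B1], [B2]. It vanishes unless $w\equiv m\bmod2$.

ii) $\cD^\vee$ is the space of equivariant maps from $M(L)$ to polynomials on $L\otimes\Q$. The bracket dual to (\ref{cob})
is the linearized Ihara bracket [B2], [Ma]. The same formula defines a bracket for rational functions.

iii) There is a homomorphism $i$ from $\mathfrak g$ to the derivations of the completed free Lie algebra on two letters $a,b$.
Let $\mathfrak u$ be the Lie algebra generated by the elliptic derivations $\varepsilon_{2n}$, $n\ge0$. Then $i(\sigma_n)$ is
the sum of a series in $\mathfrak u$ and of a derivation of $b$-degree $n$ which normalizes $\mathfrak u$ ([HM], [Do, s.~5]).
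Brown [B3] encodes these derivations by rational functions. The $b$-degree becomes the depth, the commutator becomes the
bracket in ii), and $\varepsilon_{2n}$ becomes the function $t_1^{2n-2}$. The term of $i(\xi)$ of least $b$-degree becomes the
class of $\xi$ in $\mathfrak d$.

\medskip
{\bf 3. Proof of theorem \ref{main} a) and d)}. By (\ref{dimE}), for a) it suffices to show that
$\mathfrak d\subset\tau^*\mathfrak e$ in depth $\le7$. In depth $\le5$ this holds because $\tau^*$ is bijective.

{\it Depth six.} Let $\xi\in\mathfrak g$ have weight $w$. By iii), the terms of $i(\xi)$ of $b$-degree $<w$ lie in $\mathfrak u$.
So every element of $\mathfrak d$ is a Lie polynomial in rational functions of depth one. Since $\tau$ is a morphism of Lie
coalgebras, bijective in rank one, this element vanishes on $\ker\tau$. In rank $6$ the map $\tau$ is onto. So the element
defines a polynomial-valued equivariant map on $\cL$, that is, an element of $\mathfrak e$.

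{\it Depth seven.} It suffices to show that $H_1(\mathfrak d)=0$ in depth $7$. Following [B2], use the spectral sequence
$H_*(\mathfrak d)\Rightarrow H_*(\mathfrak g)$. Its differentials preserve the weight and raise the depth. By i), a class in
$H_1(\mathfrak d)$ of depth $m>1$ must be killed by classes in $H_2(\mathfrak d)$ of smaller depth and the same parity.

Hence $H_1(\mathfrak d)=0$ in depths $2$ and $3$, and $\mathfrak d=\mathfrak e$ in depth $\le3$. So $H_2(\mathfrak d)=0$ in
depth $3$, and $H_1(\mathfrak d)=0$ in depth $5$. Thus in depth $\le5$, $\mathfrak d$ is the subalgebra of $\mathfrak e$ generated by
the depth one part and a subspace of the depth four generators. Those generators occur in no relation, so this subalgebra is a
retract of $\mathfrak e$. Therefore $H_2(\mathfrak d)=0$ in depth $5$, and $H_1(\mathfrak d)=0$ in depth $7$. This proves a).

Under the hypothesis of d), $\mathfrak d$ contains all generators of $\mathfrak e$ of weight $<w$. So it contains all of
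$\tau^*\mathfrak e$ in weight $w$ and depths $5$ and $6$, where $\tau^*$ is injective. $\square$

\bigskip\noindent{\bf REFERENCES}
\begin{itemize}\small
\item[{[AMP]}] Ash A., Miller J., Patzt P.: {\it Hopf algebras, Steinberg modules, and the unstable cohomology of $SL_n\Z$}, preprint, 2024.
\item[{[AR]}] Ash A., Rudolph L.: {\it The modular symbol and continued fractions in higher dimensions}, Invent. Math. 55 (1979).
\item[{[BS]}] Borel A., Serre J.-P.: {\it Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).
\item[{[BW]}] Borel A., Wallach N.: {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\item[{[BK]}] Broadhurst D., Kreimer D.: {\it Association of multiple zeta values with positive knots via Feynman diagrams up to 9 loops}, Phys. Lett. B 393 (1997).
\item[{[B1]}] Brown F.: {\it Mixed Tate motives over $\Z$}, Ann. of Math. 175 (2012).
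\item[{[B2]}] Brown F.: {\it Depth-graded motivic multiple zeta values}, arXiv:1301.3053.
\item[{[B3]}] Brown F.: {\it Zeta elements in depth 3 and the fundamental Lie algebra of a punctured elliptic curve}, arXiv:1504.04737.
\item[{[BMPSW]}] Br\"uck B., Miller J., Patzt P., Sroka R., Wilson J.: {\it On the codimension-two cohomology of $SL_n(\Z)$}, Adv. Math. (2024).
\item[{[CRR]}] Charlton S., Radchenko D., Rudenko D.: {\it Multiple polylogarithms and the Steinberg module}, preprint, 2025.
\item[{[CL]}] Chenevier G., Lannes J.: {\it Automorphic forms and even unimodular lattices}, Springer, 2019.
\item[{[C]}] Clozel L.: {\it Motifs et formes automorphes}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\item[{[De]}] Deng T.: {\it Vanishing near the virtual cohomological dimension of $SL_n(\Z)$}, arXiv:2610.39960.
\item[{[Do]}] Dorigoni D., Doroudiani M., Drewitt J., Hidding M., Kleinschmidt A., Schlotterer O., Schneps L., Verbeek B.: {\it Canonicalizing zeta generators: genus zero and genus one}, arXiv:2406.05099.
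\item[{[F]}] Franke J.: {\it Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. ENS 31 (1998).
\item[{[FS]}] Franke J., Schwermer J.: {\it A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998).
\item[{[G1]}] Goncharov A.B.: {\it Multiple polylogarithms, cyclotomy and modular complexes}, Math. Res. Lett. 5 (1998); arXiv:1105.2076.
\item[{[G2]}] Goncharov A.B.: {\it Multiple $\zeta$-values, Galois groups, and geometry of modular varieties}, arXiv:math/0005069.
\item[{[G3]}] Goncharov A.B.: {\it Motivic fundamental group of $\mathbb G_m-\mu_N$ and modular manifolds}, arXiv:1910.10321.
\item[{[HM]}] Hain R., Matsumoto M.: {\it Universal mixed elliptic motives}, arXiv:1512.03975.
\item[{[H]}] Horozov I.: {\it Cohomology of $GL_4(\Z)$ with non-trivial coefficients}, arXiv:math/0611847.
\item[{[IKZ]}] Ihara K., Kaneko M., Zagier D.: {\it Derivation and double shuffle relations for multiple zeta values}, Compos. Math. 142 (2006).
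\item[{[LS1]}] Lee R., Szczarba R.: {\it On the homology and cohomology of congruence subgroups}, Invent. Math. 33 (1976).
\item[{[LS2]}] Lee R., Szczarba R.: {\it On the torsion in $K_4(\Z)$ and $K_5(\Z)$}, Duke Math. J. 45 (1978).
\item[{[Ma]}] Maassarani M.: {\it Bigraded Lie algebras related to MZVs}, arXiv:1907.07200.
\item[{[MNP]}] Miller J., Nagpal R., Patzt P.: {\it Stability in the high-dimensional cohomology of congruence subgroups}, Compos. Math. 156 (2020).
\item[{[MPW]}] Miller J., Patzt P., Wilson J.: {\it On rank filtrations of algebraic $K$-theory and Steinberg modules}, arXiv:2303.00245.
\item[{[MW]}] M\oe glin C., Waldspurger J.-L.: {\it Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. ENS 22 (1989).
\item[{[NW]}] Naef F., Willwacher T.: {\it Numerical computation of linearized KV and the Deligne--Drinfeld and Broadhurst--Kreimer conjectures}, arXiv:2508.08081.
\item[{[O]}] Oxley J.: {\it Matroid theory}, 2nd ed., Oxford University Press, 2011.
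\item[{[RW]}] Robinson A., Whitehouse S.: {\it The tree representation of $\Sigma_{n+1}$}, J. Pure Appl. Algebra 111 (1996).
\item[{[W]}] Willwacher T.: {\it The triconnected Kontsevich graph complex}, preprint, 2025.
\end{itemize}

\end{document}
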